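\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{remark*}{Remark}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fj}{\mathfrak j}
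\newcommand{\fz}{\mathfrak z}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cK}{\mathcal K}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sV}{\mathsf V}
\newcommand{\sB}{\mathsf B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Multiplicity bounds independent of the local field]{Multiplicities of spherical pairs are bounded independently of the local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a spherical subgroup of a reductive group $G$ over a non-archimedean local field $F$ of large residue characteristic. We prove that
$$\dim\Hom_{H(F)}(\pi,\chi)\le C$$
for all irreducible smooth representations $\pi$ of $G(F)$ and all characters $\chi$ of $H(F)$, where $C$ depends only on the size of the equations defining $G$ and $H$. In particular $C$ does not depend on $F$, which may have positive characteristic.

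We deduce the same bound for all Ext groups, and the local field case of a conjecture of Aizenbud and Avni. An example shows that the conjecture fails for rings of integers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F$ be a field. By a \emph{spherical pair of complexity at most $n$} over $F$ we mean closed subgroups $H\subset G\subset\GL_n$, each cut out by polynomials over $F$ of degree at most $n$, such that $G$ is connected and reductive and a Borel subgroup of $G$ has an open orbit on $G/H$ over $\bar F$. The group $H$ need not be reductive, unimodular or connected. Our main result is the following.

\begin{thmA}
For every $n$ there are numbers $p_0$ and $C$ with the following property. Let $F$ be a non-archimedean local field of residue characteristic at least $p_0$, and let $(G,H)$ be a spherical pair of complexity at most $n$ over $F$. Then
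$$\dim\Hom_{H(F)}(\pi,\chi)\le C$$
for every irreducible smooth representation $\pi$ of $G(F)$ and every smooth character $\chi$ of $H(F)$.
\end{thmA}

It implies a homological version of itself.

\begin{thmB}
After enlarging $p_0$ and $C$, in the setting of Theorem A we have
$$\sum_{a\ge0}\dim\Ext^a_{H(F)}(\pi,\chi)\le C.$$
\end{thmB}

It also gives the local field case of the conjecture in \cite[\S1.1]{AA2}, an earlier form of which appears in \cite{AA1}.

\begin{corollary*}
Let $\mathbf G$ be a reductive group scheme over $\Z$, acting on a scheme $\mathbf X$ of finite type such that $\mathbf X_\C$ is spherical. There is $C$ such that $\dim\Hom_{\mathbf G(F)}(\pi,C^\infty(\mathbf X(F)))\le C$ for all non-archimedean local fields $F$ of large residue characteristic and all irreducible smooth $\pi$.
\end{corollary*}

\begin{remark*}
The conjecture in \cite{AA2} also predicts a bound for rings of integers. That prediction is false, and the Corollary is false without a condition on the residue characteristic; see Appendix \ref{AppEx}. We prove nothing for small residue characteristic, and our constants are not effective.
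\end{remark*}

\subsection{Some related results}
For the pair $(\GL_{n+1}\times\GL_n,\GL_n)$ the multiplicity is at most one over every local field of characteristic zero \cite{AGRS,AG,SZ}. For a general spherical pair the multiplicity can exceed one, and a bound independent of the representation and of the field is the natural substitute.

Such bounds are known over archimedean fields \cite{KO,KS,AGM} and over finite fields \cite{AA1,She}. Over a fixed $p$-adic field, finiteness of each multiplicity was proved for symmetric spaces in \cite{Del} and for wavefront spherical varieties of split groups in \cite{SV}. By \cite{AS} it implies finiteness of the Ext groups. As explained in \cite{AA2}, bounds independent of the local field were known essentially only for Gelfand pairs. That paper obtains such bounds for compact symmetric pairs.

Several ingredients below have precedents. Hakim and Murnaghan \cite{HM} applied Mackey theory to tame supercuspidal representations on symmetric spaces. Our estimate over the residue field extends \cite{AA1,She} to groups with a Heisenberg part. The argument of subsection \ref{SubSS} is modelled on the descent arguments of Waldspurger and DeBacker \cite{DeB}. The Key Lemma is a valued form of an isotropy property of spherical subgroups, for which see \cite{Kn,Li}. Model theory was used to bound orbital integrals uniformly in the field in \cite{CGH}.

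\subsection{Structure of the proof}
We argue by contradiction and pass to an ultraproduct of local fields. Its residue field has characteristic zero. We reduce to a supercuspidal representation, which is induced from a subgroup $K$ that is compact modulo the center. The multiplicity is then a sum over double cosets $KgH(F)$. We have to bound each term, and also the number of non-zero terms.

Each term is a multiplicity for a finite group of the form (reductive)$\,\ltimes\,$(Heisenberg). We attach to it an affine subspace $\sB_g$ of the dual of the Lie algebra. The Key Lemma says that $\sB_g$ meets every coadjoint orbit in an isotropic subvariety. This is the only use of sphericity after the first reduction. Together with Deligne--Lusztig theory it bounds the term.

If the term is non-zero, cuspidality forces the generic point of $\sB_g$ to be semistable in a strong sense. By the Key Lemma again, the generic points of all the spaces $\sB_g$ lift to a bounded number of $H$-orbits. Finally, one such orbit passes through only finitely many semistable double cosets.

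\subsection{Content of the paper}
Section \ref{Prel} collects the preliminaries and the notation. In section \ref{Desc} we descend to the residue field. In section \ref{Red} we reduce Theorem A to a geometric statement, which is proved in section \ref{Geo}. Appendix \ref{AppB} derives Theorem B and the Corollary, and Appendix \ref{AppEx} contains the examples.

\section{Preliminaries}\label{Prel}

\subsection{General notation}
If Theorem A fails for some $n$, there are local fields $F_i$ with residue characteristics $p_i\to\infty$, and pairs, representations and characters over them whose multiplicities tend to infinity. We fix such fields and a non-principal ultrafilter.
\begin{itemize}
\item From now on $F$ is the ultraproduct of the $F_i$. It is a henselian field with valuation $v$, valuation ring $O$, maximal ideal $\fp$, and residue field $k$ of characteristic zero. We write $\bar O$ for the valuation ring of $\bar F$.
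\item An \emph{internal} object is an ultraproduct of objects attached to the $F_i$. Results on local and finite fields apply to internal objects. Representations and characters are internal unless we say otherwise, and $\C$ also denotes its ultrapower.
\item A variety over $F$ or $k$ comes from a sequence of varieties of bounded complexity. By \L o\'s's theorem these have the same first-order properties for almost all $i$.
\item An internal number is \emph{bounded} if it is less than an ordinary integer. We write $a\lesssim b$ if $a/b$ is bounded, and put $q=|k|$. A variety $Y$ over $k$ has $|Y(k)|\lesssim q^{\dim Y}$.
\item $\psi$ is an additive character of $F$, trivial on $\fp$ and non-trivial on $O$. We also view it as a character of $k$.
\item We identify $\g=\Lie G$ with its dual by the trace form $\la\,,\ra$.
\end{itemize}
Theorem A thus follows from the next statement.

\begin{theorem}\label{Main}
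Let $G$ be a connected reductive group over $F$ and $H$ a spherical subgroup defined over $F$. Then $\dim\Hom_{H(F)}(\pi,\chi)$ is bounded for every irreducible smooth $\pi$ and every smooth character $\chi$.
\end{theorem}

\subsection{Geometric tools}

\begin{fact}\label{Finite}
(i) A spherical subgroup has finitely many orbits on the flag variety \cite{Br,Vi}.

(ii) The fields $F$ and $k$ have finitely many extensions of each degree. Hence, over these fields, the rational points of a homogeneous space of a linear algebraic group form finitely many orbits \cite{BS}.
\end{fact}

\begin{fact}[{\cite[Theorem 3.3.7]{CG}}]\label{OrbBorel}
In a reductive Lie algebra of characteristic zero, the intersection of an adjoint orbit with a Borel subalgebra is isotropic in the orbit.
\end{fact}

\begin{lemma}\label{Deriv}
Let $L$ be an algebraic closure of $\bar F(t_1,\dots,t_a)$, with an extension of the Gauss valuation. Then $|\partial f/\partial t_l|\le|f|$ for all $f\in L$.
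\end{lemma}
\begin{proof}
This is clear on $\bar F(t_1,\dots,t_a)$. The value group is divisible and the residue characteristic is zero, so every algebraic extension is unramified. Hence $\partial/\partial t_l$ preserves the valuation ring of $L$. Every non-zero $f$ is a unit times an element of $\bar F$.
\end{proof}

\subsection{The exponential map}\label{SubExp}
Let $F_i'$ be the unramified extension of $\Q_{p_i}$ with the same residue field as $F_i$, and let $F'$ be the ultraproduct of these fields. The valued fields $F$ and $F'$ are elementarily equivalent \cite{AK}, so they have isomorphic ultrapowers \cite{Sh}. An ultrapower of $F$ is again an ultraproduct of the $F_i$, over a larger index set. We may therefore assume that $F\cong F'$ as valued fields.

We transport the $p$-adic exponential from $F'$ to $F$. It is defined on \emph{topologically nilpotent} matrices, those whose eigenvalues have positive valuation. It is compatible with algebraic subgroups, algebraic homomorphisms and Moy--Prasad filtrations. It satisfies the Campbell--Hausdorff formula on Lie lattices of topologically nilpotent elements; see \cite[Appendix B]{DR}. Note that $\exp$ need not be internal.

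\begin{lemma}\label{Char}
Let $H$ be a connected linear algebraic group over $F$ and $\chi$ a smooth character of $H(F)$. There is a homomorphism $c_\chi:\h/[\h,\h]\to\C^\times$, not necessarily internal, with $\chi(\exp Y)=c_\chi(Y)$ for all topologically nilpotent $Y\in\h$.
\end{lemma}
\begin{proof}
Rational points of the unipotent radical of $H^{\rm der}$ are products of commutators in $H(F)$. For a semisimple group $S$ and almost all $i$, the abelianization of $S(F_i)$ has order prime to $p_i$. This follows from the Kneser--Tits theorem for isotropic simply connected groups and from \cite{Ri} for anisotropic ones. So a power of $\chi$ with exponent prime to $p_i$ comes from $A(F_i)$, where $A=H/H^{\rm der}$. On elements that generate pro-$p_i$ groups, $\chi$ itself therefore comes from a character of the group of such elements of $A(F_i)$. Compose this character with the exponential of $A$, and extend using the divisibility of $\C^\times$.
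\end{proof}

\subsection{Finite groups}\label{SubFin}

\begin{lemma}\label{Major}
Let $\sG$ be a connected reductive group over $k$ and $\rho_0$ an irreducible character of $\sG(k)$. There is a non-negative combination $\Psi$ of irreducible characters, in which $\rho_0$ has coefficient at least $1$, with the following property. For every semisimple $s\in\sG(k)$, with connected centralizer $L$,
$$\sum_{u\in L(k)\ \rm unipotent}|\Psi(su)|^2\lesssim q^{\dim L-\rk\sG}.$$
\end{lemma}
\begin{proof}
By a regular embedding we may assume that the center is connected. By \cite[Theorem 4.23 and \S4.26]{Lu} the irreducible characters fall into families of bounded size. The degrees in one family have bounded ratios. Moreover, the span of the Deligne--Lusztig characters has a basis each member of which involves a single family.

The regular character lies in this span \cite[\S7]{DL}. Hence so does $\Psi=\rho_0(1)^{-1}\sum\tau(1)\tau$, where $\tau$ runs over the family of $\rho_0$. The norm of $\Psi$ is bounded, and it involves a single Lusztig series. So it is a combination of boundedly many Deligne--Lusztig characters with bounded coefficients. By the character formula, $u\mapsto\Psi(su)$ is a similar combination of Green functions of $L$. Their orthogonality relations give the estimate \cite[Theorems 4.2 and 6.9]{DL}.
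\end{proof}

Let $\sV$ be a symplectic $\sG$-module. Put $\sJ=\sG\ltimes\sV$ and $\fj=\Lie\sJ$. The Heisenberg group and $\psi$ define a central extension $\widetilde\sJ$ of $\sJ(k)$ by $\C^\times$. Let $\omega$ be its Heisenberg--Weil representation.

We identify $\fj^*$ with the functionals on the extended Lie algebra that equal $1$ on its central line. This gives an affine action of $\sJ$ on $\fj^*$, with symplectic orbits. Every $\xi\in\fj^*$ is uniquely of the form
$$\xi=e\cdot\eta=\eta+e\cdot0,\qquad e\in\sV,\quad \eta=\eta(\xi)\in(\Lie\sG)^*.$$
The orbits are the sets $\sV\cdot\mathcal O$, where $\mathcal O$ is a coadjoint orbit of $\sG$. A nilpotent $Y\in\fj(k)$ has an exponential in $\widetilde\sJ$, and Kirillov's formula reads
\begin{equation}\label{Weil}
\tr\omega(\exp Y)=q^{-\dim\sV/2}\sum_{e\in\sV(k)}\psi(\la e\cdot0,Y\ra).
\end{equation}
If a semisimple $s\in\sG(k)$ fixes $Y$, then $\tr\omega(s\exp Y)$ is the same expression for $\sV^s$, times a sign that depends only on $s$. Indeed, the Weil character of an element $g$ without fixed vectors is a sign determined by $\det(g-1)$; see \cite{Ge}.

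\subsection{Tame supercuspidal representations}
We use the following result of Yu and Fintzen \cite{Yu,Fi1,Fi2}, which applies because $p_i\to\infty$.

\begin{fact}\label{YuFact}
After a twist by a character, every irreducible supercuspidal representation of $G(F)$ is compactly induced from a representation $\rho$ of a subgroup $K$ of the following form.

(i) There are twisted Levi subgroups $G'=G^0\subsetneq\dots\subsetneq G^d=G$ with $Z(G')/Z(G)$ anisotropic, a point $y$ of the building of $G'$ that maps to a vertex $[y]$ of the reduced building, and numbers $0<r_0<\dots<r_{d-1}$. Put $s_j=r_j/2$. Then
$$K=G'(F)_{[y]}K_1,\qquad K_1=G'(F)_{y,0+}\prod_jG^{j+1}(F)_{y,s_j},\qquad K_+=G'(F)_{y,0+}\prod_jG^{j+1}(F)_{y,s_j+}.$$

(ii) For $j<d$ there is a character $\phi_j$ of $G^j(F)$ of depth $r_j$. On $G^j(F)_{y,r_j}$ it is represented by an element $\Gamma_j$ of the center $\fz_j$ of $\g^j$. We have $v(\beta(\Gamma_j))=-r_j$ for every root $\beta$ of $G^{j+1}$ that is not a root of $G^j$.

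(iii) Extend $\phi_j$ to $K_+$ by making it trivial on the part of $G(F)_{y,s_j+}/G(F)_{y,r_j+}$ that corresponds to $(\g^j)^\perp$. Let $\theta$ be the product of these extensions. Then $\rho=\rho_{-1}\otimes\kappa$, where $\kappa$ is irreducible on $K_1$ and $\theta$-isotypic on $K_+$. The representation $\rho_{-1}$ is trivial on $K_1$ and cuspidal on $G'(F)_{y,0}/G'(F)_{y,0+}$.
\end{fact}

\subsection{Specific notation}\label{SubSpec}
Fix data as in Fact \ref{YuFact}, and assume that $H$ is connected.
\begin{itemize}
\item $Z$ is the connected center of $G$, and $K^\circ=G'(F)_{y,0}K_1$. The index $[K:Z(F)K^\circ]$ is bounded, since the Kottwitz homomorphism controls it in terms of the root datum of $G'$ and its Galois action.
\item $V_j$ is the orthogonal complement of $\g^j$ in $\g^{j+1}$, and $V=\bigoplus V_j$. The map $\pr_j$ is the orthogonal projection of $\g$ to $\fz_j$.
\item The point $y$ and the numbers $s_j$ have bounded denominators. Fix a rational $\varepsilon>0$, less than all $s_j$, such that the filtration of $\g(F)$ at $y$ has no jump in any $[s_j-\varepsilon,s_j)$. Fix a finite Galois extension $E/F$ that splits $G'$, makes $y$ hyperspecial, and has $\varepsilon$ and all $s_j$ in its value group.
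\item $\cK$ is the smooth group scheme over $O_E$ with $\cK(O_E)=G'(E)_{y,0}\prod G^{j+1}(E)_{y,s_j}$. It is an iterated dilatation of the reductive model of $G$ given by $y$. We write $\fk$ for its Lie algebra, $\fk^*$ for the dual lattice, $\fk_F=\fk\cap\g(F)$ and $\fk_+=\fp_E\fk\cap\g(F)$.
\item $\cK'$ and $\fk'$ are defined in the same way, with $s_j-\varepsilon$ in place of $s_j$. The groups $\cK(O_E)$ and $\cK'(O_E)$ have the same Galois-fixed points, and these lie in $K$.
\item The special fiber of $\cK$ is $\sJ=\sG\ltimes\sV$, where $\sG$ is the reduction of $G'$ and $\sV$ is the vector group obtained from $\fk\cap V$. The map $\cK\to\cK'$ kills $\sV$ on special fibers.
\item A subscript $0$ on a group over the residue field denotes the identity component of the fixed points of inertia. This is a group over $k$. By tame descent \cite{KP}, $K^\circ/K_+=\sJ_0(k)$.
\item For $g\in G(F)$ put $H_g=gHg^{-1}$ and $\chi_g(h)=\chi(g^{-1}hg)$. The closure of $H_g$ in $\cK$ is flat, hence smooth by Cartier's theorem. Its special fiber $\sH_g$ has as Lie algebra the reduction of $\fk\cap\h_g$. By Hensel's lemma and tame descent, $\sH_{g,0}(k)$ lies in the image of $K^\circ\cap H_g$.
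\item $\Gamma^0=\sum\Gamma_j$, and $\fd=\{Y\in\fz_{0,0+}:\pr_jY\in\fz_{j,r_j}\text{ for all }j\}$.
\end{itemize}

\begin{definition}
A \emph{linear datum} is a pair $(\Gamma,\zeta)$ with $\Gamma\in\fz_0(F)$, $\la\Gamma-\Gamma^0,\fd\ra\subset\fp$, and $\zeta\in\g(F)$ orthogonal to $[\h,\h]$.
\end{definition}

The condition on $\Gamma$ says that $\Gamma-\Gamma^0\in\fz_{0,0}+\sum\fz_{j,(-r_j)+}$. So the weights $\beta$ of $V_j$ satisfy $v(\beta(\Gamma))=-r_j$. The form $\la\Gamma,[X,Y]\ra$ is integral on $\fk$, and it induces a symplectic form on $\sV$ that does not depend on $\Gamma$. The group $\cK$ preserves $\Gamma+\fk^*$. After subtracting $\Gamma$, this action reduces to the affine action of $\sJ$ on $\fj^*$ from subsection \ref{SubFin}.

\begin{definition}
Fix a linear datum. Call $g\in G(F)$ \emph{integral} if
$$B_g=\Ad(g)(\zeta+\h^\perp)\cap(\Gamma+\fk^*)$$
is non-empty. In this case $\Ad(g)\zeta-\Gamma$ reduces to a functional $\bar\zeta_g$ on $\Lie\sH_g$, and $B_g-\Gamma$ reduces to
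$$\sB_g=\{\xi\in\fj^*:\ \xi|_{\Lie\sH_g}=\bar\zeta_g\}.$$
This is an affine space of dimension $\dim G/H$.
\end{definition}

\section{Descent to the residue field}\label{Desc}

\subsection{Reduction to supercuspidal representations}\label{SubCusp}
Any irreducible $\pi$ is a quotient of a representation parabolically induced from an irreducible supercuspidal representation $\sigma$ of the Levi quotient $M$ of a parabolic subgroup $P$. By Fact \ref{Finite}, $H(F)$ has finitely many orbits on $P(F)\backslash G(F)$. They filter the induced representation.

By Frobenius reciprocity, the orbit of $g$ contributes $\Hom_{(P\cap H_g)(F)}(\sigma,\chi')$ for some character $\chi'$. Let $H_M$ be the image of $P\cap H_g$ in $M$. The kernel is unipotent, so this space is either zero or of the form $\Hom_{H_M(F)}(\sigma,\chi'')$. A Borel subgroup of $P$ has finitely many orbits on $P/(P\cap H_g)$, so $H_M$ is spherical in $M$.

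It therefore suffices to prove Theorem \ref{Main} for supercuspidal $\pi$. We may replace $H$ by its identity component, and twist $\pi$ and $\chi$ by a character of $G(F)$. So we are in the setting of subsection \ref{SubSpec}, and Mackey's formula gives
\begin{equation}\label{Mackey}
\Hom_{H(F)}(\pi,\chi)=\prod_{g\in K\backslash G(F)/H(F)}\Hom_{K\cap H_g}(\rho,\chi_g).
\end{equation}
We say that $g$ \emph{contributes} if its factor is non-zero. In that case $\theta=\chi_g$ on $K_+\cap H_g$.

\subsection{The finite quotient}
Put $c(Y)=\prod_jc_{\phi_j}(\pr_jY)$, in the notation of Lemma \ref{Char}. This is a character of $\g(F)$ that factors through $\pr_0$. On $\fd$ it equals $\psi(\la\Gamma^0,\cdot\ra)$. We write $\bar Y$ for the reduction of $Y\in\fk$.

\begin{lemma}\label{Iota}
The reduction map $K^\circ\to\sJ_0(k)$ lifts to an internal homomorphism $\iota:K^\circ\to\widetilde\sJ_0$ such that $\iota|_{K_+}=\theta$ and
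\begin{equation}\label{IotaEq}
\iota(\exp Y)=c(Y)\exp\bar Y
\end{equation}
for all topologically nilpotent $Y\in\fk_F$.
\end{lemma}
\begin{proof}
A bracket of elements of two different summands of $\g=\g^0\oplus\bigoplus V_j$, or of two elements of $\g^0$, is killed by $\pr_0$. The bracket of two elements of $\fk\cap V_j$ lies in $[\g^{j+1},\g^{j+1}]$ and has depth at least $r_j$. Hence $\pr_0[\fk_F,\fk_F]\subset\fd$. On the $O$-span of the brackets, $c$ is therefore $\psi(\la\Gamma^0,\cdot\ra)$, which is the cocycle that defines $\widetilde\sJ_0$.

Let $\fn\subset\fk_F$ be the preimage of a subalgebra of $\Lie\sJ_0$ that contains $\sV_0$ and consists of nilpotent elements. By the Campbell--Hausdorff formula, \eqref{IotaEq} defines a homomorphism on $\exp\fn$. In particular it defines one on $K_1$, and this one is equivariant under $G'(F)_{y,0}$. On $G'(F)_{y,0}$ we put $\iota(g)=\bar g\prod\phi_j(g)$. The two definitions agree on the intersection, so they give a homomorphism on $K^\circ$. It satisfies \eqref{IotaEq} on each $\exp\fn$, because this group is generated by $K_1$ and its intersection with $G'$.

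The characters $\iota|_{K_+}$ and $\theta$ agree on $G'(F)_{y,0+}$. Both are trivial on $\exp Y$ for $Y\in\fk_+\cap V_j$. So they are equal.

It remains to see that $\iota$ is internal. It is so on $G'(F)_{y,0}$ and on $K_+$. For $Y\in\fk_F\cap V_j$, let $h$ be any element of $G^{j+1,\rm der}(F)$ congruent to $1+Y+Y^2/2$ modulo depth $r_j+$. Then $h^{-1}\exp Y\in\ker\theta$, so $\iota(h)=\exp\bar Y$. These internal rules determine $\iota$.
\end{proof}

By the Stone--von Neumann theorem, $\kappa$ and $\omega\circ\iota$ agree on $K_1$. So on $K^\circ$ they differ by a character of $\sG_0(k)$. Consequently
\begin{equation}\label{Decomp}
\rho|_{K^\circ}\ \text{ is a sum of boundedly many representations }\ \rho_0\otimes(\omega\circ\iota),
\end{equation}
where $\rho_0$ is an irreducible cuspidal representation of $\sG_0(k)$.

\subsection{Linearization}
The characters $c$ and $c_\chi$ need not come from linear functionals. However, any finite number of double cosets behave as if they did.

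\begin{proposition}\label{Lin}
Given finitely many contributing elements, there is a linear datum for which each of them, say $g$, is integral and has the following property. The map $\chi_g^{-1}\iota$ induces a homomorphism $\iota_g:\sH_{g,0}(k)\to\widetilde\sJ_0$, and
$$\iota_g(\exp Y)=\psi(-\bar\zeta_g(Y))\exp Y\qquad\text{for all nilpotent }Y\in\Lie\sH_{g,0}(k).$$
\end{proposition}
\begin{proof}
The homomorphism $\chi_g^{-1}\iota$ is trivial on $K_+\cap H_g$, so $\iota_g$ exists and is internal. Let $N_g$ be the $O$-span of the topologically nilpotent elements of $\fk_F\cap\h_g$. It is finitely generated and contains $\fk_+\cap\h_g$.

The character $Y\mapsto c_\chi(\Ad(g^{-1})Y)c(Y)^{-1}$ of $N_g$ is trivial on $\fk_+\cap\h_g$. The quotient of $N_g$ by this submodule is spanned by finitely many nilpotent lines. On each of them the character is internal, since by \eqref{IotaEq} it can be read off from $\iota_g$. Hence the character equals $\psi\circ\ell_g$ for an $O$-linear map $\ell_g:N_g\to k$.

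Let $N\subset\fz_0\times\h/[\h,\h]$ be the sum of $\fd\times0$ and of the images of the $N_g$ under $Y\mapsto(\pr_0Y,\Ad(g^{-1})Y)$. On each summand, the character $(c^{-1},c_\chi)$ is the composition of $\psi$ with an $O$-linear map to $k$. These maps are compatible. Indeed, multiplying a relation between the summands by an arbitrary $a\in O$ shows that the corresponding sum $b$ of values has $\psi(ab)=1$, so $b=0$.

We obtain an $O$-linear map $N\to k$. The module $N$ is free, so the map lifts to an $F$-linear functional, which we write as $(-\Gamma,\zeta)$. Then $(\Gamma,\zeta)$ is a linear datum, and $\Ad(g)\zeta-\Gamma$ reduces to $\ell_g$ on $N_g$.

Since $E/F$ is tame, $\fk\cap\h_g$ is spanned by elements $aY$ with $Y\in\fk_F\cap\h_g$ and $-1<v(a)\le0$, where $Y\in\fk_+$ if $v(a)<0$. The functional $\Ad(g)\zeta-\Gamma$ maps $\fk_+\cap\h_g$ into $\fp$, and hence $\fk_F\cap\h_g$ into $O$. So it is integral on $\fk\cap\h_g$, which means that $g$ is integral. The last formula follows from \eqref{IotaEq}, because a nilpotent element of $\Lie\sH_{g,0}(k)$ lifts to a topologically nilpotent element of $\fk_F\cap\h_g$.
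\end{proof}

\section{Reduction to the geometric statement}\label{Red}

\subsection{The geometric statement}
By a \emph{normed module} we mean a representation $U$ of $G'/Z$ over $F$, together with a Galois-stable lattice in $U(E)$ on which the reductive model of $G'$ acts. For a non-zero $w\in U(F)$, let $\bar w$ be the reduction of a primitive multiple of $w$. For $\eta\in(\Lie\sG)^*$, call $(\bar w,\eta)$ \emph{semistable} if the closure of its $\sG$-orbit contains no point $(0,\eta')$. Equivalently, some $\sG$-invariant polynomial, homogeneous of positive degree in the first variable, does not vanish at $(\bar w,\eta)$. This is an open condition on $\eta$.

\begin{definition}
An integral element $g$ is \emph{semistable} if $(\bar w,\eta(\xi))$ is semistable for the generic point $\xi$ of $\sB_g$, for every normed module $U$ and every non-zero $w\in U(F)$.

Two elements $g,g'\in G(F)$ are \emph{equivalent} if $g'\in\cK'(\bar O)\,g\,(HZ)(\bar F)$.
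\end{definition}

\begin{theorem}[geometric statement]\label{GeoStat}
Fix a linear datum.

(i) If $g$ is integral, then $\sB_g$ meets every $\sJ$-orbit in $\fj^*$ in an isotropic subvariety.

(ii) The semistable elements lie in at most $N_0$ equivalence classes. Here $N_0$ is an ordinary integer that does not depend on the linear datum.

(iii) Each equivalence class meets only finitely many double cosets $KgH(F)$.
\end{theorem}

In this section we assume the geometric statement and deduce Theorem \ref{Main}. In the next two subsections $g$ contributes, and the linear datum is given by Proposition \ref{Lin}. We drop the subscript $g$ from $\sH_{g,0}$, $\sB_g$ and $\bar\zeta_g$.

\subsection{The size of one term}

\begin{proposition}\label{OneTerm}
The dimension of $\Hom_{K\cap H_g}(\rho,\chi_g)$ is bounded.
\end{proposition}
\begin{proof}
By \eqref{Decomp} it suffices to bound the dimension of the $\sH_0(k)$-invariants in $\rho_0\otimes(\omega\circ\iota_g)$. Take $\Psi$ from Lemma \ref{Major}, viewed as a function on $\sJ_0(k)$. The dimension is at most
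$$\frac1{|\sH_0(k)|}\sum_{h\in\sH_0(k)}\Psi(h)\tr\omega(\iota_gh)=\frac1{|\sH_0(k)|}\sum_sA_s,$$
where $A_s$ collects the terms with semisimple part $s$.

Step 1. Reduction to an estimate for $A_s$.\\
Each $s$ lies in a maximal $k$-torus $T$ of $\sH_0$, and these tori form boundedly many conjugacy classes. Fix $T$. Replacing $g$ by an element of $K^\circ g$, we may assume that $T\subset\sG_0$.

For $s\in T(k)$, let $\fj_s$, $\h_s$ and $\sV_s$ be the fixed spaces of $s$ in $\Lie\sJ_0$, $\Lie\sH_0$ and $\sV_0$. Let $L$ be the connected centralizer of $s$ in $\sG_0$, and $b=\dim\sV_s$. Let $S$ be the largest subtorus of $T$ that acts trivially on $\fj_s$, and $t=\dim S$. The number of $s\in T(k)$ with a given $t$ is $\lesssim q^t$. The class of $s$ has $\lesssim q^{\dim\sH_0-\dim\h_s}$ elements. So it suffices to prove
\begin{equation}\label{As}
|A_s|\lesssim q^{\dim\h_s-t}.
\end{equation}

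Step 2. Fourier transform.\\
Define $f$ on $\Lie L(k)$ by $f(Y)=\Psi(s\exp Y)$ for nilpotent $Y$, and by zero elsewhere. Write $f(Y)=q^{-\dim L}\sum_\eta\hat f(\eta)\psi(\la\eta,Y\ra)$. The unipotent elements of $\sH_0(k)$ that commute with $s$ are the exponentials of the nilpotent elements of $\h_s(k)$. An element of $\h_s$ is nilpotent exactly when its image in $\Lie L$ is. We apply Proposition \ref{Lin} and the form of \eqref{Weil} for $s\exp Y$, and sum over $\h_s(k)$. This gives
\begin{equation}\label{Four}
|A_s|=q^{\dim\h_s-\dim L-b/2}\,\Big|\sum_{\xi\in\sB_s(k)}\hat f(\eta(\xi))\Big|,\qquad \sB_s=\{\xi\in\fj_s^*:\xi|_{\h_s}=\bar\zeta\}.
\end{equation}

Step 3. The estimate.\\
Identify $\fj_s^*$ with the vectors in $\fj^*$ fixed by $s$ and by inertia. Then $\sB_s=\sB\cap\fj_s^*$. The orbits of $L\ltimes\sV_s$ are symplectic subvarieties of $\sJ$-orbits. By Theorem \ref{GeoStat}(i), for each $L(k)$-orbit $\mathcal O$ there are thus $\lesssim|\mathcal O|^{1/2}q^{b/2}$ points $\xi\in\sB_s(k)$ with $\eta(\xi)\in\mathcal O$.

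The torus $S$ is central in $L$ and acts trivially on $\sV_s$. Hence all the $\eta(\xi)$ lie in the set $\mathcal E=\{\eta:\eta|_{\Lie S}=\bar\zeta\}$. This set consists of $\lesssim q^{\rk L-t}$ orbits of $L(k)$. Since $f$ is supported in $[\Lie L,\Lie L]$, the function $\hat f$ is invariant under central translations. By Plancherel's formula and Lemma \ref{Major},
$$\sum_{\eta\in\mathcal E}|\hat f(\eta)|^2=q^{\dim L-t}\sum_Y|f(Y)|^2\lesssim q^{2\dim L-\rk L-t}.$$
By the Cauchy--Schwarz inequality, the sum in \eqref{Four} is
$$\lesssim q^{b/2}\sum_{\mathcal O\subset\mathcal E}|\mathcal O|^{1/2}|\hat f(\mathcal O)|\lesssim q^{b/2+\dim L-t}.$$
This proves \eqref{As}.
\end{proof}

\subsection{Semistability}\label{SubSS}

\begin{proposition}\label{SS}
The element $g$ is semistable.
\end{proposition}
\begin{proof}
Fix $U$ and $w$. By openness, it suffices to find one $\xi\in\sB$ with $(\bar w,\eta(\xi))$ semistable. By \eqref{Decomp} there are a cuspidal $\rho_0$ and a non-zero $\sH_0(k)$-invariant functional $\ell$ on $\rho_0\otimes(\omega\circ\iota_g)$. In Steps 1 and 2 we work over a finite residue field, for almost all $i$.

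Step 1. An extremal point.\\
Let $\mathcal V$ be the vector building of $\sG_0$ over $k$. Its apartments are the real cocharacter spaces of the maximal split tori. We divide it by the central directions. These come from $Z$, since $[y]$ is a vertex and $Z(G')/Z$ is anisotropic, so they act trivially on $\bar w$.

A point $u\in\mathcal V$ defines subspaces $\fn_{u,>1}\subset\fn_{u,\ge1}$ of $\Lie\sG_0$, spanned by the weights that are $>1$ and $\ge1$ on $u$. Let $N_{u,>1}\subset N_{u,\ge1}$ be the corresponding unipotent subgroups of $\sG_0(k)$. Put
$$\mathcal S=\{u\in\mathcal V:\ \ell\text{ is non-zero on }\rho_0^{N_{u,>1}}\otimes\omega\}.$$
This set contains $0$. It is closed, because $N_{u',>1}\supset N_{u,>1}$ for $u'$ near $u$. It is bounded, because $\rho_0$ is cuspidal and for large $u$ the group $N_{u,>1}$ contains the unipotent radical of a proper parabolic subgroup. Let $m(u)$ be the least weight of $u$ that occurs in $\bar w$. The function $m$ is continuous and concave. Let $u_0$ be a point where it attains its maximum on $\mathcal S$.

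Step 2. Construction of $\xi$.\\
The group $N_{u_0,\ge1}/N_{u_0,>1}$ is abelian. So $\ell$ is non-zero on $a\otimes\omega$ for some vector $a$ on which $N_{u_0,\ge1}$ acts by a character $\psi\circ\eta_0\circ\log$. Let $\mathfrak q=\fn_{u_0,\ge1}\oplus\sV_0$. The group $\exp(\mathfrak q\cap\Lie\sH_0)$ has a non-zero invariant functional on $a\otimes\omega$. Average the character of $a\otimes\omega$ over this group, using \eqref{Weil} and Proposition \ref{Lin}. We find $e\in\sV_0(k)$ such that $e\cdot\eta_0$ and $\bar\zeta$ agree on $\mathfrak q\cap\Lie\sH_0$. A common extension of these two functionals is a Galois-fixed point $\xi\in\sB$, and $\eta=\eta(\xi)$ restricts to $\eta_0$.

The set $\mathcal C=\{u:\eta|_{\fn_{u,>1}}=0\}$ is convex and contains $u_0$. If $u\in\mathcal C$ is near $u_0$, then $N_{u,>1}\subset N_{u_0,\ge1}$ and $N_{u,>1}$ fixes $a$. Hence $u\in\mathcal S$. So $u_0$ is a local maximum of $m$ on $\mathcal C$, and by concavity $m$ is bounded above on $\mathcal C$.

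Suppose that a cocharacter $u$ of $\sG_0$ over $k$ has only positive weights on $\bar w$ and only non-negative weights on $\eta$. Then $\mathcal C$ contains the ray through $u$, and $m$ is unbounded on it. So no such cocharacter exists.

Step 3. Rationality.\\
We return to the ultraproduct. If $(\bar w,\eta)$ is not semistable, Kempf's theorem \cite{Ke} gives a canonical class of cocharacters of $\sG$ with the above two properties. This class is a torsor under the unipotent radical of a parabolic subgroup. The Galois group of $F$ fixes $\eta$ and the line through $\bar w$, so it preserves the class. In characteristic zero such a torsor has a fixed point. This point is a cocharacter of $\sG_0$ over $k$, contrary to Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Propositions \ref{Lin} and \ref{SS}, any finite set of contributing elements is semistable for one linear datum. By Theorem \ref{GeoStat}(ii) it lies in at most $N_0$ equivalence classes. Neither $N_0$ nor the equivalence relation depends on the datum. So all contributing elements lie in at most $N_0$ classes. By Theorem \ref{GeoStat}(iii), only finitely many factors in \eqref{Mackey} are non-zero. Each has bounded dimension by Proposition \ref{OneTerm}.
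\end{proof}

\section{Proof of the geometric statement}\label{Geo}

Fix a linear datum. Fix a maximal torus and a Borel subgroup of the reductive model of $G'$, with Lie algebras $\mathfrak t\subset\mathfrak b'$. Let $B$ be a Borel subgroup of $G$ whose Lie algebra contains $\mathfrak b'$. Let $\Omega$ be a sufficiently saturated and homogeneous algebraically closed valued extension of $\bar F$.

\subsection{Preliminaries on the slice}

\begin{lemma}\label{Slice}
Let $L$ be an algebraically closed valued extension of $\bar F$, with valuation ring $O_L$.

(i) Every $\xi\in\Gamma+\fk^*(O_L)$ equals $\Ad(j)(\Gamma+\eta)$, where $\eta\in\g^0(O_L)$ and $j\in\cK(O_L)$ reduces to an element of $\sV$. The reduction of $\eta$ is $\eta(\overline{\xi-\Gamma})$.

(ii) If $\gamma\in G(L)$ maps $\Gamma+\eta$ to $\Gamma+\eta'$, with $\eta,\eta'\in\g^0(O_L)$, then $\gamma\in G'(L)$.
\end{lemma}
\begin{proof}
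(i) The condition $\Ad(j^{-1})\xi\in\g^0$ consists of $\dim V$ equations on $\cK$. On the special fiber, $\sV$ acts by translations, simply transitively, on the $\sV^*$-component of $\fj^*$. So the equations have a smooth solution in $\sV$, and Hensel's lemma lifts it.

(ii) Conjugating by $G'$, we may assume that the semisimple parts are $\Gamma+a$ and $\Gamma+a'$, with $a,a'\in\mathfrak t(O_L)$. They are conjugate under an element $\sigma$ of the Weyl group of $G$, and $\sigma\Gamma-\Gamma$ is integral. So the average of the $\sigma^l\Gamma$ differs from $\Gamma$ by an integral element. It is fixed by $\sigma$, and only roots of $G'$ vanish on it. Hence $\sigma$ lies in the Weyl group of $G'$. The centralizer of $\Gamma+a$ is connected and has its Lie algebra in $\g^0$, so it lies in $G'$ as well.
\end{proof}

\subsection{The Key Lemma}
The following is part (i) of the geometric statement.

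\begin{lemma}[Key Lemma]\label{Key}
Let $g$ be integral and let $\mathcal O$ be a coadjoint orbit of $\sG$. Then every irreducible subvariety $Y\subset\sB_g\cap\sV\cdot\mathcal O$ is isotropic in $\sV\cdot\mathcal O$.
\end{lemma}
\begin{proof}
Conjugating $H$ and $\zeta$, we may assume that $g=1$. Let $a=\dim Y$ and take $L$ as in Lemma \ref{Deriv}. Its residue field is an algebraic closure of the function field of $Y$. Lift the generic point of $Y$ to a point $\xi$ of $B_1$ over $L$. By Lemma \ref{Slice} and the properness of the flag variety of $G'$,
$$\xi=\Ad(x)(\Gamma+\eta),\qquad x\in\cK(O_L),\quad\eta\in\mathfrak b'(O_L).$$
Let $\lambda$ be the $\mathfrak t$-component of $\Gamma+\eta$. The reduction $\bar\eta$ lies in the fixed orbit $\mathcal O$, so $\lambda-\Gamma$ is congruent to a constant. Write $\partial_l=\partial/\partial t_l$. By Lemma \ref{Deriv}, $|\partial_l\lambda|<1$.

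We compute the differential of the form $\alpha=\la\xi,dx\cdot x^{-1}\ra$ in two ways.

By Fact \ref{Finite}(i), $x=hx_0b$ with $h\in H(L)$, $x_0\in G(\bar F)$ and $b\in B(L)$. Let $\tau$ be the torus component of $b$. Since $\xi\in\zeta+\h^\perp$,
$$\alpha=\la\zeta,dh\cdot h^{-1}\ra+\la\lambda,d\log\tau\ra.$$
The first summand is closed, because $\zeta$ vanishes on $[\h,\h]$. Hence
\begin{equation}\label{dalpha}
d\alpha=\la d\lambda\wedge d\log\tau\ra.
\end{equation}
We have no control on the size of $\tau$, but Lemma \ref{Deriv} gives $|\partial_l\log\tau|\le1$. Therefore $|d\alpha(\partial_l,\partial_m)|<1$.

On the other hand, put $X_l=x^{-1}\partial_lx\in\fk(O_L)$. Then $\alpha(\partial_l)=\la\Gamma+\eta,X_l\ra$, and
$$d\alpha(\partial_l,\partial_m)=\la\partial_l\eta,X_m\ra-\la\partial_m\eta,X_l\ra-\la\Gamma+\eta,[X_l,X_m]\ra.$$
Since $\bar\eta\in\mathcal O$, we can write $\partial_l\bar\eta=[A_l,\bar\eta]$ with $A_l\in\Lie\sG$. The tangent space to $Y$, translated by $\bar x^{-1}$, is spanned by the vectors $(\bar X_l+A_l)\cdot\bar\eta$. By the last formula, the symplectic form takes on two such vectors the value
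$$-\overline{d\alpha(\partial_l,\partial_m)}+\la\bar\eta,[A_l,A_m]\ra.$$
We have shown that the first term is zero. The second is zero by Fact \ref{OrbBorel}, since $\bar\eta$ varies in the intersection of $\mathcal O$ with a Borel subalgebra.
\end{proof}

\subsection{Generic points}
Let $r$ be the dimension of the image of $\zeta+\h^\perp$ in $\g/\!/G$.

\begin{lemma}\label{GenOrb}
If $\xi$ is a generic point of $\zeta+\h^\perp$, then $H\xi$ is open in the fiber of $\zeta+\h^\perp\to\g/\!/G$ through $\xi$, and
$$\dim H\xi=\tfrac12\dim G\xi=\dim G/H-r.$$
\end{lemma}
\begin{proof}
Repeat the computation of Lemma \ref{Key} with $G'=G$ and without valuations. Now $d\lambda=0$, so \eqref{dalpha} shows that $\zeta+\h^\perp$ meets every adjoint orbit in an isotropic subvariety.

The fiber through $\xi$ meets finitely many $G$-orbits, so near $\xi$ it lies in $G\xi$. By generic smoothness it has codimension $r$ and tangent space $T=[\g,\xi]\cap\h^\perp$. The space $T$ is isotropic. It is also the symplectic orthogonal of its subspace $[\h,\xi]$. Hence $T=[\h,\xi]$, and this space is Lagrangian.
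\end{proof}

Call a point of $B_g$ over $\Omega$ \emph{generic} if it reduces to a generic point of $\sB_g$ over the residue field of $\bar F$. For such $\xi$, the point $\Ad(g^{-1})\xi$ is generic in $\zeta+\h^\perp$ over $\bar F$.

\begin{proposition}\label{Common}
There is $N_0$, independent of the linear datum, with the following property. One can choose a generic $\xi_g\in B_g$ for each integral $g$ so that the points $\Ad(g^{-1})\xi_g$ lie in at most $N_0$ orbits of $H(\Omega)$.
\end{proposition}
\begin{proof}
Let $\xi\in B_g$ be generic. As in the proof of Lemma \ref{Key}, it is conjugate under $\cK(O_\Omega)$ to $\Gamma+\eta$ with $\eta\in\mathfrak b'(O_\Omega)$. Let $\lambda$ be the $\mathfrak t$-component of $\Gamma+\eta$.

By the Key Lemma, the generic fiber of the map $\sB_g\to(\Lie\sG)^*/\!/\sG$ has dimension at most
$$\tfrac12(\dim\sG\bar\eta+\dim\sV)\le\tfrac12(\dim G'\eta+\dim V)=\tfrac12\dim G\xi.$$
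By Lemma \ref{GenOrb} the image of this map has dimension at least $r$. So some $r$ coordinates of $\lambda-\Gamma$ have algebraically independent reductions. The valuation on the field that they generate over $\bar F$ is the Gauss valuation.

The point $\lambda$ lies on the preimage $\mathfrak c\subset\mathfrak t$ of the closure of the image of $\zeta+\h^\perp$. This variety has dimension $r$ and does not depend on $g$. So $\bar F(\lambda)$ is a finite extension of the field generated by those $r$ coordinates. The number of possibilities for this extension and its valuation is bounded in terms of $\deg\mathfrak c$. After applying automorphisms of $\Omega$ over $\bar F$ to the points $\xi$, we may assume that $\lambda$ takes boundedly many values.

For each value of $\lambda$, Lemma \ref{GenOrb} bounds the number of $H$-orbits by the number of components of the corresponding fiber. This number and $\deg\mathfrak c$ are bounded independently of $\zeta$, as $\zeta$ varies in an algebraic family.
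\end{proof}

\subsection{Semistable points on one orbit}
Part (ii) of the geometric statement follows from Proposition \ref{Common} and the next result.

\begin{proposition}\label{Same}
Let $g,g'$ be semistable, and let $\xi\in B_g$ and $\xi'\in B_{g'}$ be generic. If $\Ad(g'^{-1})\xi'=\Ad(hg^{-1})\xi$ for some $h\in H(\Omega)$, then $g$ and $g'$ are equivalent.
\end{proposition}
\begin{proof}
By Chevalley's theorem there are a representation $W$ of $G/Z$ over $F$ and a vector $x_0\in W(F)$ whose line has stabilizer $HZ$. Put $x=gx_0$ and $x'=g'x_0$. Let $W_m$ be the span of $Gx_0^{\otimes m}$. Let $\Lambda_m(x)\subset W_m(E)$ be the lattice generated by $x^{\otimes m}$ under $\cK'$. It is Galois-stable. As the residue characteristic is zero, it is also the lattice generated by $x^{\otimes m}$ under $\fk'$.

Write $\xi=\Ad(j)(\Gamma+\eta)$ and $\xi'=\Ad(j')(\Gamma+\eta')$ as in Lemma \ref{Slice}(i). The element $\gamma=j'^{-1}g'hg^{-1}j$ maps $\Gamma+\eta$ to $\Gamma+\eta'$. By Lemma \ref{Slice}(ii) it lies in $G'(\Omega)$. Thus
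\begin{equation}\label{Conj}
\gamma\eta=\eta',\qquad\gamma j^{-1}x=a\,j'^{-1}x',
\end{equation}
where $a\in\Omega^\times$ is the scalar by which $h$ acts on $x_0$.

Step 1. Comparison of norms.\\
Let $\nu:W_m\to U$ be a $G'$-map over $F$ to a normed module. Let $|\nu|_x$ be the largest norm of an element of $\nu(\Lambda_m(x))$. We claim that
\begin{equation}\label{Norms}
|\nu|_x=|a|^m|\nu|_{x'}.
\end{equation}
We may assume that $\nu\ne0$. For $z\in W$ with $z^{\otimes m}\in W_m$, define
$$w(z)\in U'=\Hom\Big(\bigoplus_{l\le l_0}V^{\otimes l},U\Big),\qquad w(z)(Y_1\otimes\dots\otimes Y_l)=\nu(Y_1\cdots Y_l\,z^{\otimes m}).$$
The map $w$ is $G'$-equivariant. The lattice $\fk'\cap V$ makes $U'$ a normed module. For large $l_0$, the Poincar\'e--Birkhoff--Witt theorem gives $|w(x)|=|\nu|_x$ and $|w(x')|=|\nu|_{x'}$.

The element $j$ reduces to the identity in $\cK'$, so it acts trivially on the reduction of $\Lambda_m(x)$. Hence $w(j^{-1}x)$ and $w(x)$ have the same norm and the same reduction. The same holds for $j'$ and $x'$.

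Since $g$ is semistable and $\xi$ is generic, some $\sG$-invariant polynomial, homogeneous of degree $l>0$ in the first variable, is non-zero at $(\overline{w(x)},\bar\eta)$. By complete reducibility it lifts to a $G'$-invariant polynomial $P$ with integral coefficients and the same homogeneity. Using \eqref{Conj} and the integrality of $\eta'$, we obtain
$$|\nu|_x^l=|P(w(j^{-1}x),\eta)|=|P(a^mw(j'^{-1}x'),\eta')|\le(|a|^m|\nu|_{x'})^l.$$
The opposite inequality follows by symmetry. This proves \eqref{Norms}.

Step 2. Comparison of lattices.\\
Formula \eqref{Norms} also holds for maps $\nu$ defined over $E$. To see this, apply it to the direct sum of the Galois conjugates of $\nu$. In residue characteristic zero, a lattice with an action of the reductive model of $G'$ has the form $\bigoplus U_b\otimes M_b$. Here $U_b$ is a fixed lattice in an irreducible representation, and $M_b$ is a lattice in the multiplicity space. Such a lattice is determined by the norms of its images under all $\nu$. So we may rescale $x'$ by an element of $E^\times$ of absolute value $|a|$, and then $\Lambda_m(x)=\Lambda_m(x')$ for all $m$.

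Step 3. Comparison of orbits.\\
Let $z\in\cK'(O_\Omega)$ reduce to the generic point of the special fiber. For a homogeneous polynomial $f$ of degree $m$ over $\bar F$, the number $|f(zx)|$ is the maximum of $|f|$ on $\Lambda_m(x)$, where $f$ is viewed as a linear form on $W_m$. By Step 2, $|f(zx)|=|f(zx')|$.

By quantifier elimination for algebraically closed valued fields, the $\cK'(\bar O)$-orbit of the line through $x$ is defined by a Boolean combination of inequalities $|f_1|\le|f_2|$ between such polynomials. The line through $zx$ satisfies this condition, so the line through $zx'$ does too. Hence $x$ and $x'$ span lines in one $\cK'(O_\Omega)$-orbit, and therefore in one $\cK'(\bar O)$-orbit.
\end{proof}

\subsection{Rational orbits}
We prove part (iii) of the geometric statement. Let $X=G/HZ$. By Fact \ref{Finite}(ii), $H(F)Z(F)$ has finite index in $(HZ)(F)$. Also $Z(F)\subset K$. So it suffices to show that, for $x\in X(F)$, the set $\cK'(\bar O)x\cap X(F)$ lies in finitely many $K$-orbits.

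Let $\sJ'$ be the special fiber of $\cK'$. The closure of the stabilizer of $x$ in $\cK'$ is smooth. Let $\mathsf S$ be its special fiber and $Q=\sJ'/\mathsf S$. Reduction gives a Galois-equivariant map $\cK'(\bar O)x\to Q$. Its fibers are the orbits of the kernel of reduction.

The inertia group acts on $Q$ through a finite group $I$. Taking $I$-invariants in tangent spaces shows that the orbits of $\sJ'^I$ on $Q^I$ are open, so there are finitely many. By Fact \ref{Finite}(ii), the Galois-fixed points of $\sJ'$ have finitely many orbits on the Galois-fixed points of $Q$. By tame descent, the Galois-fixed points of $\sJ'$ lift to $K$.

It remains to consider two points of $X(F)$ in the same fiber. They are conjugate under the kernel of reduction over a finite Galois extension $E'/F$. For almost all $i$, the conjugating elements form a torsor under a pro-$p_i$ group, and $[E':F]$ is prime to $p_i$. So the torsor has a Galois-fixed point, which lies in $K$. This completes the proof of Theorem \ref{GeoStat}, and with it the proof of Theorem A.

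\appendix

\section{Theorem A implies Theorem B and the Corollary}\label{AppB}

\begin{proof}[Proof of Theorem B]
The space $\Ext^a_{H(F)}(\pi,\chi)$ is dual to the homology $H_a(H(F),\pi\otimes\chi^{-1})$. By Frobenius reciprocity it is also an Ext group for $G(F)$, so it vanishes when $a$ exceeds the rank of $G$. It therefore suffices to show, in the ultraproduct, that the homology has bounded dimension for each fixed $a$.

Suppose first that $\pi$ is supercuspidal. Let $\Lambda$ be a cocompact lattice in the maximal split torus of $Z\cap H$. If $\Lambda$ acts non-trivially on $\pi\otimes\chi^{-1}$, all the homology vanishes. Otherwise $\pi\otimes\chi^{-1}$ is a projective representation of $H(F)/\Lambda$, because its matrix coefficients have compact support on this group. Then $H_a\cong H_0\otimes\bigwedge^a(\Lambda\otimes\C)$, and Theorem \ref{Main} applies.

Next, let $I$ be parabolically induced from an irreducible supercuspidal representation. We use the filtration of subsection \ref{SubCusp}. Shapiro's lemma, and the exactness of coinvariants for unipotent groups, reduce each piece to the previous case for a pair $(M,H_M)$.

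In general there is an exact sequence $0\to\pi'\to I\to\pi\to0$, in which the length of $\pi'$ is at most the order of the Weyl group. The long exact sequence bounds $H_a$ for $\pi$ by $H_a$ for $I$ and $H_{a-1}$ for $\pi'$. We conclude by induction on $a$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Again we work in the ultraproduct. The variety $\mathbf X_F$ has finitely many geometric orbits, and all stabilizers are spherical. By Fact \ref{Finite}(ii), $\mathbf G(F)$ has finitely many orbits on $\mathbf X(F)$. A map $\pi\to C^\infty(\mathbf X(F))$ is determined by its evaluations at one point of each orbit. Each evaluation is a functional invariant under the stabilizer, so Theorem \ref{Main} applies.
\end{proof}

\section{Two examples}\label{AppEx}
In this appendix $F$ is an ordinary non-archimedean local field.

\subsection{Rings of integers}
Let $T\subset B\subset\GL_2$ be the diagonal torus and the upper triangular subgroup. The space $\mathbf X=(\GL_2\times T)/\Delta T$ is spherical. Let $\alpha=\alpha_1\otimes\alpha_2$ be a character of $T(O/\fp^m)$ such that $\alpha_1/\alpha_2$ has conductor $m$. The representation $\tau$ of $\GL_2(O/\fp^m)$ induced from the character $\alpha$ of $B(O/\fp^m)$ is irreducible.

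The lower unipotent matrices with entry $z\in\fp/\fp^m$ represent $m$ orbits of $T(O)$ on the projective line over $O/\fp^m$, one for each valuation of $z$. The stabilizer of such a point commutes with the corresponding matrix, so it acts on the fiber by $\alpha$. Hence $\alpha$ occurs in $\tau$ at least $m$ times. So $\tau\otimes\alpha^{-1}$ occurs in $C^\infty(\mathbf X(O))$ at least $m$ times. The multiplicities are thus unbounded for every $F$.

\subsection{Small residue characteristic}
Let $\mathbf X$ be the variety of maximal tori of $\mathrm{PGL}_2$. The orbits on $\mathbf X(F)$ correspond to the quadratic \'etale algebras over $F$. For a finite extension $F$ of $\Q_2$, the trivial representation therefore occurs in $C^\infty(\mathbf X(F))$ with multiplicity $2^{[F:\Q_2]+2}$.

\end{document}
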